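\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\tr}{\operatorname{tr}}

\title{Optimal approximation of real matrices by integral matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $n\geq 22$ and let $\Omega$ be a compact subset of $SL_n(\R)$. We prove that for every $A\in\Omega$ and every positive integer $m$ there is an integral matrix $B$ of determinant $m$ with $|m^{-1/n}B-A|\ll_\Omega m^{-1/(2n)}$. The best exponent previously known was $1/(4n)$. It is due to Harman, who also showed that $1/(2n)$ cannot be exceeded. We show in addition that $1/(2n)$ is the correct exponent for all large $m$, and not only along a subsequence. It follows that Hecke orbits in the space of unimodular lattices have covering exponent $2n/(n+1)$. For $12\leq n\leq 21$ we improve Harman's exponent without reaching $1/(2n)$.
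\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of results}
We start with a consequence of our results for Hecke points. Let $\mathcal X_n=SL_n(\Z)\backslash SL_n(\R)$ be the space of unimodular lattices, with the distance induced by a left-invariant Riemannian metric. For $x\in\mathcal X_n$ and $m\geq1$, let $\mathcal H_m(x)$ be the set of lattices $m^{-1/n}x'$, where $x'\subset x$ and $x/x'$ is cyclic of order $m$. This Hecke orbit has $m^{n-1+o(1)}$ points, and it equidistributes as $m\to\infty$; see Clozel, Oh and Ullmo \cite{COU}. How large a ball can it miss? Covering questions of this kind were studied by Chiu \cite{Chiu}. By comparing volumes, the orbit misses some ball of radius $m^{-1/(n+1)-o(1)}$. For $n\geq3$, the operator bounds of \cite{COU} show that it meets every ball of radius $m^{-1/(2n^2-2)+\epsilon}$ centered in a fixed compact set; see \cite[Proposition 4]{Gao}. We determine the exponent in all large dimensions.

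\begin{cor}\label{hecke}
Let $n\geq22$ and let $\mathcal C\subset\mathcal X_n$ be compact. For all $x,y\in\mathcal C$ and all $m\geq 1$,
\[
\operatorname{dist}(y,\mathcal H_m(x))\ll_{\mathcal C} m^{-\frac1{2n}}.
\]
If $\mathcal C$ has nonempty interior, then for each fixed $x$ the maximum of the left hand side over $y\in\mathcal C$ is $m^{-\frac{1}{2n}+o(1)}$.
\end{cor}

The corollary comes from a problem about matrices. Write $|\cdot|$ for the Euclidean norm of a vector or a matrix. For a compact set $\Omega\subset SL_n(\R)$, define
\[
\rho_\Omega(m):=\max_{A\in\Omega}\ \min\big\{|m^{-1/n}B-A| : B\in M_n(\Z),\ \det B=m\big\}.
\]
One asks for the largest $\beta$ such that $\rho_\Omega(m)\ll m^{-\beta+\epsilon}$ for every $\epsilon>0$. For $n=2$, Tijdeman \cite{Tij} obtained $\beta=1/18$, Harman \cite{Har} obtained $1/8$, and Sardari \cite{Sar} obtained $1/6$. For $n\geq3$, Harman \cite[Theorem 3]{Har} obtained $\beta=1/(4n)$. He also showed, by considering the identity matrix, that $\beta$ cannot exceed $1/(2n)$ \cite[Theorem 1]{Har}. Kamber and Varj\'u \cite[Section 1]{KV} record $1/(4n)$ as the best known exponent and raise the possibility that $1/(2n)$ is the truth. Recently Gao \cite[Theorem 3]{Gao} reached $1/(2n)$ at each fixed rational matrix, with a constant depending on that matrix, and on bounded sets of unit lower triangular matrices. Our main theorem gives this exponent everywhere, with no loss of $\epsilon$.

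\begin{thm}\label{main}
Let $n\geq22$ and let $\Omega\subset SL_n(\R)$ be compact. Then
\[
\rho_\Omega(m)\ll_\Omega m^{-\frac1{2n}}\qquad\text{for all } m\geq1.
\]
\end{thm}

We prove it in a stronger form, which prescribes the elementary divisors of $B$ and covers ten more dimensions. Put
\[
\kappa_n:=\max\Big(2,\frac{n+10}{n-6}\Big).
\]
Then $\kappa_n=2$ for $n\geq22$, and $\kappa_n<4$ for $n\geq12$.

\begin{thm}\label{strong}
Let $n\geq12$ and let $\Omega\subset SL_n(\R)$ be compact. For every $A\in\Omega$ and every $m\geq1$ there is $B\in M_n(\Z)$ such that $\det B=m$, the group $\Z^n/\Z^nB$ is cyclic, and
\[
|m^{-1/n}B-A|\ll_\Omega m^{-\frac{1}{\kappa_n n}}.
\]
\end{thm}

\begin{rem}
We do not determine the optimal exponent for $2\leq n\leq21$. For $n\leq11$ we prove no new upper bound.
\end{rem}

The next theorem shows that Theorem~\ref{main} is sharp. Its first assertion is essentially Harman's obstruction; see also \cite[Section 6.3]{Gao}. The second shows that no large determinant has a better exponent.

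\begin{thm}\label{repthm}
Let $n\geq2$ and let $\Omega\subset SL_n(\R)$ be compact with nonempty interior. Then $\rho_\Omega(m)\gg_\Omega m^{-\frac1{2n}}$ for infinitely many $m$. Moreover, for every $\epsilon>0$ and every $m\geq1$,
\[
\rho_\Omega(m)\gg_{\Omega,\epsilon}m^{-\frac1{2n}-\epsilon}.
\]
\end{thm}

Fix $x$ and a compact set $\mathcal C$ with nonempty interior. Let $v(m)$ be the largest volume of a ball centered in $\mathcal C$ that misses $\mathcal H_m(x)$. Since $\dim\mathcal X_n=n^2-1$, Corollary~\ref{hecke} gives the covering exponent
\[
\lim_{m\to\infty}\frac{\log\#\mathcal H_m(x)}{\log (1/v(m))}=\frac{2n}{n+1}\qquad(n\geq22).
\]

\subsection{Further background and techniques}
The ratio $2n/(n+1)$ also occurs in the congruence analogue of our problem. Kamber and Varj\'u \cite{KV} proved that every element of $SL_n(\Z/q\Z)$ has a lift of norm $O(q^2\log q)$, and that some element has no lift of norm less than $q^{2+o(1)}$. The pigeonhole bound there is $q^{1+1/n}$. The second part of Theorem~\ref{repthm} is an archimedean counterpart of their lower bound. For approximation of almost every point of the symmetric space, which is a different question, see Jana and Kamber \cite{JK}.

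The lifts in \cite{KV} are built by fixing $n-1$ rows and solving a linear equation for the last one. One row is not enough in our problem. Put $R=m^{1/(2n)}$. The entries of $B$ have size $R^2$ and may move by $O(R)$. The determinant then moves through an interval of length about $R^{2n-1}$, whereas a single row has only about $R^n$ positions.

We therefore construct a larger family on which the determinant is linear. We require the last $n-3$ rows of $B$ to lie in a lattice $\Lambda$ of rank $n-2$ and small determinant. If each of the first three rows is then moved by a vector of $\Lambda$, the determinant changes by a linear form in $3(n-2)$ variables. By transference, this form takes the value we need unless a certain bilinear system has a small nonzero solution. We choose the last $n-3$ rows at random and show that such a solution is unlikely.

As in inverse Littlewood--Offord theory \cite{TV}, we sort the possible solutions by the probability that a random row satisfies them. When this probability is unusually large, the solution lies in a sublattice of unusually small determinant, and such sublattices can be counted. The smallest of them contribute a term that decays only with $|B-m^{1/n}A|/m^{1/(2n)}$. This is where the exponent $1/(2n)$ enters the proof.

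\subsection*{Notation}
We write $\langle t\rangle$ for the distance from $t\in\R$ to the nearest integer. Implied constants may always depend on $n$ and $\Omega$.

\section{Repulsion by rational matrices}\label{srep}

Here we prove Theorem~\ref{repthm}. The mechanism is the one in \cite[Theorem 1]{Har} and, for general rational points on quadrics, in \cite[Section 2]{Sar}. An integral linear form that is stationary at $A$ cannot reach an integer value near $A$. To treat every $m$, we use several such matrices $A$ at once.

\begin{lem}\label{trace}
Let $G\in M_n(\Z)$ have determinant $g>0$, and put $A=g^{1/n}G^{-1}$. Every $B\in M_n(\Z)$ of determinant $m\geq1$ satisfies
\[
|m^{-1/n}B-A|\gg_G m^{-\frac1{2n}}\big\langle n(mg)^{1/n}\big\rangle^{1/2}.
\]
\end{lem}

\begin{proof}
Put $x=(mg)^{1/n}$ and $E=m^{-1/n}BA^{-1}-I$. Then $|E|\ll_G|m^{-1/n}B-A|$, and we may assume that $|E|\leq1$. From $\det(I+E)=1$ we get $\tr E\ll|E|^2$. The matrix $BG=x(I+E)$ is integral, and its trace is $nx+O(x|E|^2)$. Hence $\langle nx\rangle\ll x|E|^2$.
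\end{proof}

\begin{proof}[Proof of Theorem~\ref{repthm}]
Consider the real number field generated by the positive $n$-th roots of the first $s$ primes. Each of these primes ramifies in it, so its degree $N$ tends to infinity with $s$. It has a $\Q$-basis $\omega_1=1,\omega_2,\dots,\omega_N$ with $\omega_j=d_j^{1/n}$ for positive integers $d_j$.

Since $SL_n(\Q)$ is dense in $SL_n(\R)$, there are rational matrices $G_j$ with $\det G_j=d_j$ and $\omega_jG_j^{-1}\in\Omega$. Let $h\geq1$ be a common denominator of their entries, and put $z=nhm^{1/n}$. Lemma~\ref{trace}, applied to the matrices $hG_j$, gives
\[
\rho_\Omega(m)\gg_s m^{-\frac1{2n}}\max_{1\leq j\leq N}\langle z\omega_j\rangle^{1/2}.
\]
As $m$ grows, $z$ tends to infinity in steps that tend to zero. So $\langle z\rangle\geq1/4$ infinitely often, which proves the first assertion.

For a basis $1,\omega_2,\dots,\omega_N$ of a real number field, one has $\max_j\langle q\omega_j\rangle\gg q^{-1/(N-1)}$ for all integers $q\geq1$; see \cite[Chapter V]{CasDA}. Take $q$ to be the integer nearest to $z$. Then $\langle q\omega_j\rangle\ll_s\langle z\omega_j\rangle+\langle z\rangle$, so $\max_j\langle z\omega_j\rangle\gg_s z^{-1/(N-1)}$. The second assertion follows on taking $s$ large.
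\end{proof}

\section{A family on which the determinant is linear}\label{slin}

The rest of the paper is devoted to Theorem~\ref{strong}. This section reduces it to the absence of small solutions of a bilinear system.

\subsection{Facts from the geometry of numbers}
Let $\mathcal N$ be a lattice of rank $d$ in a Euclidean space, with successive minima $\lambda_1\leq\dots\leq\lambda_d$ and dual lattice $\mathcal N^*$. The zero lattice has determinant $1$. We use the following standard facts, in which the constants depend only on $d$; see \cite{CasGN,Sch}.
\begin{enumerate}
\item[(G1)] We have $\lambda_1\cdots\lambda_d\asymp\det\mathcal N$, and $\mathcal N$ has a basis whose $j$-th vector has length $\asymp\lambda_j$. We call such a basis reduced.
\item[(G2)] The number of vectors of length at most $t$ is $\ll\prod_j\max(1,t/\lambda_j)$.
\item[(G3)] We have $\lambda_d(\mathcal N)\lambda_1(\mathcal N^*)\asymp1$, and every point of the real span of $\mathcal N$ is within $O(\lambda_d)$ of $\mathcal N$.
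\item[(G4)] Let $\mathcal N'\subset\mathcal N$ be a primitive sublattice. Its annihilator in $\mathcal N^*$ has determinant $\det\mathcal N'/\det\mathcal N$. Its dual is the orthogonal projection of $\mathcal N^*$ to its span.
\end{enumerate}

\subsection{Parameters and coordinates}
Put $l=n-3\geq9$ and
\[
\delta=\frac{\max(0,19-l)}{l-3},\qquad \eta=\frac{4}{3(l-2)}\leq\frac4{21},
\]
so that $\kappa_n=2+\delta$. Let $D_0\geq1$ be a constant, to be chosen in Section~\ref{sfinal}. Until that choice is made, implied constants are independent of $D_0$, and $m$ is assumed large in terms of $n$, $\Omega$ and $D_0$. Define $R$ by $m^{1/n}=D_0R^{2+\delta}$, and set
\[
X=m^{1/n},\qquad Y=X/R,\qquad D=Y/R=D_0R^{\delta},\qquad L=\lceil R^\eta\rceil.
\]
Fix a prime $Q\in[RL,2RL]$ and put $T=XQ$. Our aim is to find $B$ with $|B-XA|\ll Y$.

Split the rows of $A$ into groups of sizes $3$ and $l$, and the columns into groups of sizes $2$ and $l+1$:
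\[
A=\begin{pmatrix}A_1&A_2\\A_3&A_4\end{pmatrix}.
\]
Some $l\times l$ minor of the last $l$ rows has absolute value $\gg1$. After multiplying on the right by a signed permutation matrix of determinant $1$, we may assume that it uses the last $l$ columns. There is then an $n\times3$ matrix $J$ with $|J|\ll1$, whose first three rows form the identity matrix, such that $AJ=\binom{S}{0}$. The $3\times3$ matrix $S$ satisfies $|Sw|\asymp|w|$ for all $w\in\R^3$.

For a row vector $\xi\in[0,1]^2$, define an $(l+1)\times2$ matrix $\alpha(\xi)$ and a $3\times2$ matrix $F(\xi)$ by
\[
J\binom{I_2}{\xi}=\binom{I_2}{\alpha(\xi)},\qquad F(\xi)=S\binom{I_2}{\xi}.
\]
The first row of $\alpha(\xi)$ is $\xi$, both singular values of $F(\xi)$ are $\asymp1$, and
\begin{equation}\label{kernel}
A_1+A_2\alpha(\xi)=F(\xi),\qquad A_3+A_4\alpha(\xi)=0.
\end{equation}

\subsection{The obstructions}
We will choose three integral matrices $a$, $P$ and $M$, in this order. The first has size $(l+1)\times2$, has first row $Q\xi$ with $\xi\in[0,1]^2$, and satisfies
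\begin{equation}\label{conda}
|a/Q-\alpha(\xi)|\ll 1/R,\qquad a\text{ has rank $2$ modulo }Q.
\end{equation}
Write $F=F(\xi)$ and
\[
\Lambda=\{z\in\Z^{l+1}: za\equiv0 \bmod Q\}.
\]
Then $\det\Lambda=Q^2$, and $\Lambda^*$ is generated by $\Z^{l+1}$ and the two columns of $a/Q$.

The matrix $P$ has size $3\times2$, with columns $P_1,P_2$, and satisfies
\begin{equation}\label{condP}
|P-TF|\ll T/R,\qquad \mu:=P_1\times P_2\text{ is a primitive vector}.
\end{equation}
Note that $|\mu|\asymp T^2$. Finally, $M$ has size $l\times(l+1)$, with rows $r_1,\dots,r_l$, and satisfies
\begin{equation}\label{condM}
|M-XA_4|\ll Y,\qquad r_1,\dots,r_l\text{ are part of a basis of }\Lambda.
\end{equation}
Fix $C_1$, depending only on $n$ and $\Omega$, such that $|P|\leq C_1T$ and $|M|\leq C_1X$ for large $m$.

Let $\mathcal Y$ be the set of nonzero $2\times(l+1)$ matrices $y$ with rows $y_1,y_2\in\Lambda^*$ and $|y|\leq C_1RQ$. We call $y\in\mathcal Y$ an \emph{obstruction} for $M$ if, for each $1\leq i\leq l$,
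\begin{equation}\label{obs}
y\,r_i^T=P^Tu_i\qquad\text{for some }u_i\in\Z^3\text{ with }|u_i|\leq C_1R.
\end{equation}

\begin{prop}\label{criterion}
Suppose that \eqref{conda}, \eqref{condP} and \eqref{condM} hold, and that $M$ has no obstruction. Then there is $B\in M_n(\Z)$ such that $\det B=m$, the group $\Z^n/\Z^nB$ is cyclic, and $|B-XA|\ll Y$.
\end{prop}

\begin{proof}
For a real $3\times(l+1)$ matrix $Z$, put
\[
B(Z)=\begin{pmatrix}(P-Za)/Q&Z\\-Ma/Q&M\end{pmatrix}
=\begin{pmatrix}P/Q&Z\\0&M\end{pmatrix}\begin{pmatrix}I_2&0\\-a/Q&I_{l+1}\end{pmatrix}.
\]
By \eqref{kernel}--\eqref{condM},
\begin{equation}\label{close}
|Z-XA_2|\ll Y\quad\Longrightarrow\quad|B(Z)-XA|\ll Y.
\end{equation}
The matrix $B(Z)$ is integral exactly when $Z$ is integral and $Za\equiv P\bmod Q$. Since $a$ has rank $2$ modulo $Q$, these $Z$ form a coset $Z_0+\Lambda^3$. Here $\Lambda^3$ denotes the matrices whose three rows lie in $\Lambda$.

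Define a column vector $\nu$ by $z\nu=Q^{-2}\det\binom{z}{M}$ for all row vectors $z$. By \eqref{condM}, the map $z\mapsto z\nu$ sends $\Lambda$ onto $\Z$, and its real kernel is the row space of $M$. Expanding along the first two columns of the block triangular factor gives
\[
\det B(Z)=\mu^TZ\nu.
\]
As $\mu$ is primitive, this linear form maps $\Lambda^3$ onto $\Z$. Hence the set of $Z$ for which $B(Z)$ is integral of determinant $m$ is a coset $Z_1+\mathcal K$, where
\[
\mathcal K=\{E\in\Lambda^3:\mu^TE\nu=0\}.
\]

By \eqref{close}, $\det B(XA_2)=m(1+O(1/R))$. Multiplying $XA_2$ by a scalar $1+O(1/R)$ therefore gives a real matrix $Z_*$ with $\det B(Z_*)=m$ and $|Z_*-XA_2|\ll Y$. The difference $Z_*-Z_1$ lies in the real span of $\mathcal K$. We claim that $\lambda_1(\mathcal K^*)>1/Y$. Granting this, (G3) gives $Z\in Z_1+\mathcal K$ with $|Z-Z_*|\ll Y$, and $B=B(Z)$ has the required size and determinant.

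To prove the claim, take $W\in\mathcal K^*$ with $|W|\leq1/Y$. By (G4), $W$ is orthogonal to $\mu\nu^T$ and has the form $K-\theta\mu\nu^T$, where $\theta\in\R$ and the rows of $K$ lie in $\Lambda^*$. Since $P^T\mu=0$ and $M\nu=0$, we may put
\[
y=P^TW=P^TK,\qquad u_i=Wr_i^T=Kr_i^T.
\]
The rows of $y$ lie in $\Lambda^*$, and $|y|\leq C_1T/Y=C_1RQ$. Also $u_i\in\Z^3$, $|u_i|\leq C_1R$ and $yr_i^T=P^Tu_i$. There is no obstruction, so $y=0$. Thus each $u_i$ is an integral multiple of $\mu$, and $u_i=0$ because $|\mu|>C_1R$. Now $P^TW=0$ and $WM^T=0$, which means that $W\in\R\mu\nu^T$. Hence $W=0$.

Finally, choose $E\in\Lambda^3$ with $\mu^TE\nu=1$. Then $B(Z+tE)=B+tB'$ with $B'$ integral, and its determinant is $m+t$. Differentiating at $t=0$ gives $\tr(\operatorname{adj}(B)B')=1$. So the minors of $B$ of order $n-1$ are coprime, and $\Z^n/\Z^nB$ is cyclic.
\end{proof}

\section{Construction of the lattice $\Lambda$}\label{slattice}

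The matrix $F=F(\xi)$ determines a Euclidean norm on $\R^3$:
\[
\|u\|^2=R^{-2}|u|^2+|F^Tu|^2.
\]
Its unit ball is comparable to a tube of length $R$ and radius $1$, so $\Z^3$ has determinant $\asymp1/R$ in this norm. Let $\|\cdot\|_*$ be the dual norm. Since $\|u\|\ll|u|$, we have $\|p\|_*\gg|p|$. We need a choice of $a$ for which neither $\Lambda^*$ nor $(\Z^3,\|\cdot\|_*)$ has a very short vector.

\begin{prop}\label{lattice}
There are a matrix $a$ satisfying \eqref{conda} and a number $\tau\asymp R^{-2/3}$ with the following properties.
\begin{enumerate}
\item[(i)] Every nonzero $p\in\Z^3$ has $\|p\|_*\gg R^{1/3}$.
\item[(ii)] Every nonzero $x\in\Lambda^*$ has $|x|\geq\tau$.
\item[(iii)] The number of $x\in\Lambda^*$ with $|x|\leq t$ is $\ll(t/\tau)^4$ for $\tau\leq t\leq1$, and $\ll Q^2t^{l+1}$ for $t\geq1$.
\end{enumerate}
\end{prop}

We choose $a$ at random, with rows $a_0,a_1,\dots,a_l$. The row $a_0$ is uniform in $\{0,\dots,Q-1\}^2$, and $\xi=a_0/Q$. Given $a_0$, the remaining rows are independent. Each is the entrywise integer part of the corresponding row of $Q\alpha(\xi)$, plus a uniform element of $\{0,\dots,L-1\}^2$. The first condition in \eqref{conda} then holds. Put
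\[
\sigma=c_0R^{-1/3},\qquad\tau=c_0R^{-2/3},
\]
where $0<c_0<1$ is a small constant. The implied constants in the next two lemmas do not depend on $c_0$. The proposition is proved after them.

\begin{lem}\label{tube}
The probability that $\|u\|<\sigma$ for some nonzero $u\in\Z^3$ is $O(c_0^3)$.
\end{lem}

\begin{proof}
Such a vector has $|u|<\sigma R$. Write $S^Tu=(w_1,w_2,w_3)^T$, a vector of length $\asymp|u|$. The inequality $|F^Tu|<\sigma$ reads
\[
|(w_1,w_2)+w_3\xi|<\sigma.
\]
It forces $|w_3|\gg|u|$, and so confines $\xi$ to a disc of radius $O(\sigma/|u|)$. Since $\sigma/|u|>1/R\geq1/Q$, this has probability $O(\sigma^2/|u|^2)$. The sum over $0<|u|<\sigma R$ is $O(\sigma^3R)=O(c_0^3)$.
\end{proof}

\begin{lem}\label{short}
The probability that $\max_{0\leq j\leq l}\langle a_j\cdot c/Q\rangle<\tau$ for some nonzero $c\in(\Z/Q\Z)^2$ is $O(c_0)$.
\end{lem}

\begin{proof}
For $k\in\Z/Q\Z$, put
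\[
\pi(k)=L^{-1}\#\{b\in\Z:|b|<L,\ \langle bk/Q\rangle\leq2\tau\}.
\]
We first show that
\begin{equation}\label{pisum}
\sum_{k\bmod Q}\pi(k)^{l/2}\ll R^{1/3}.
\end{equation}
The number $L\pi(k)$ counts the pairs $(b,e)\in\Z^2$ with $|b|<L$, $|e|\leq2\tau Q$ and $e\equiv bk\bmod Q$. The determinant of two such pairs is divisible by $Q$ and has absolute value at most $4\tau LQ<Q$. So the pairs are collinear. They are the multiples $j(b_0,e_0)$ with $|j|\leq h$, for some integer $0\leq h<L$, and $\pi(k)=(2h+1)/L$.

The classes $k$ with $h=0$ contribute at most $QL^{-l/2}\ll RL^{1-l/2}\leq R^{1/3}$, by the choice of $\eta$. Suppose that $h\geq1$ and $s/2<L/h\leq s$, with $s$ a power of $2$. Then $\pi(k)\ll1/s$, $0<|b_0|\leq s$ and $|e_0|\ll sR^{1/3}$. The pair $(b_0,e_0)$ determines $k$, so these classes contribute $O(s^{2-l/2}R^{1/3})$. Summing over $s$ proves \eqref{pisum}.

Now fix $c=(c_1,c_2)\neq0$. As $Q$ is prime, $a_0\cdot c$ is uniform modulo $Q$. The condition for $j=0$ therefore has probability $O(\tau)$. Given $a_0$, the condition for each $j\geq1$ has probability at most $\min(\pi(c_1),\pi(c_2))$. To see this, fix one coordinate of $a_j$ and subtract two admissible values of the other. The probability in the lemma is thus
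\[
\ll\tau\sum_{c_1,c_2}\pi(c_1)^{l/2}\pi(c_2)^{l/2}\ll\tau R^{2/3}=c_0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{lattice}]
Fix $c_0$ so small that some $a$ avoids the events in both lemmas. The lattice $(\Z^3,\|\cdot\|)$ then has determinant $\asymp1/R$ and first minimum $\gg R^{-1/3}$. By (G1) its last minimum is $\ll R^{-1/3}$, and (i) follows from (G3). Avoiding the event in Lemma~\ref{short} gives both (ii) and the rank condition in \eqref{conda}.

The successive minima $\lambda_j$ of $\Lambda^*$ lie in $[\tau,1]$, because $\Z^{l+1}\subset\Lambda^*$. Their product is $\asymp Q^{-2}$. So (G2) gives (iii) for $t\geq1$. If $t=\tau^{1-s}$ with $0\leq s\leq1$, then $\max(1,t/\lambda_j)\leq\lambda_j^{-s}$, and the count is $\ll Q^{2s}$. Since $\eta<1/3$, we have $Q^2\ll\tau^{-4}$. Hence $Q^{2s}\ll(t/\tau)^4$.
\end{proof}

\section{The probability of an obstruction}\label{sobs}

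Fix $a$ as in Proposition~\ref{lattice}, and any $P$ satisfying \eqref{condP}. Let $w_0,\dots,w_l$ be a reduced basis of $\Lambda$. By (G3) and Proposition~\ref{lattice}(ii), we have $|w_j|\ll R^{2/3}$. For $1\leq i\leq l$, choose $r_i^0\in\Lambda$ within $O(R^{2/3})$ of the $i$-th row of $XA_4$, and put
\begin{equation}\label{box}
\mathcal B_i=\Big\{r_i^0+\sum_{j=0}^l k_jw_j: k_j\in\Z,\ |k_j|\leq Y/|w_j|\Big\}.
\end{equation}
By (G1), $\#\mathcal B_i\gg Y^{l+1}/Q^2$. Choose the rows $r_i\in\mathcal B_i$ of $M$ uniformly and independently. Every choice satisfies $|M-XA_4|\ll Y$.

\begin{prop}\label{prob}
The probability that $M$ has an obstruction is $O(D_0^{3-l})$.
\end{prop}

We first bound the probability for a single $y$. We then divide $\mathcal Y$ into two sets and sum over each.

\subsection{The lattice attached to $y$}
Equip $\mathcal D=\Lambda\oplus\Z^3$ and its dual $\mathcal D^*=\Lambda^*\oplus\Z^3$ with the dual Euclidean norms
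\[
\|(z,u)\|^2=Y^{-2}|z|^2+\|u\|^2,\qquad \|(x,p)\|_*^2=Y^2|x|^2+\|p\|_*^2.
\]
All lengths and determinants in these two lattices refer to these norms. In particular,
\begin{equation}\label{detD}
\det\mathcal D\asymp Q^2Y^{-l-1}R^{-1}.
\end{equation}
It follows from \eqref{condP} that
\begin{equation}\label{normP}
\|u\|\asymp|u|/R+|P^Tu|/T,\qquad \|P_j\|_*\ll T.
\end{equation}

For $y\in\mathcal Y$, put $g_j=(y_j,-P_j)\in\mathcal D^*$ for $j=1,2$. Since $YRQ=T$, we have $\|g_j\|_*\ll T$. Among all sublattices of $\mathcal D^*$, of any rank, that contain $g_1$ and $g_2$, choose one of least determinant and call it $\Gamma(y)$.

\begin{lem}\label{single}
The probability that $y$ is an obstruction is $\ll(R/\det\Gamma(y))^l$. All successive minima of $\Gamma(y)$ are $O(T)$.
\end{lem}

\begin{proof}
Let $\mathcal N\subset\mathcal D$ be the annihilator of $g_1$ and $g_2$, that is, the set of $(z,u)$ with $yz^T=P^Tu$. Suppose that $(r,u)$ and $(r',u')$ both solve \eqref{obs}, with $r,r'\in\mathcal B_i$. Their difference lies in $\mathcal N$. We have $|r-r'|\ll Y$ and $|u-u'|\ll R$, and also
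\[
|P^T(u-u')|=|y(r-r')^T|\ll T.
\]
By \eqref{normP}, the difference has length $O(1)$.

Let $\mathcal N'$ be the intersection of $\mathcal N$ with the span of its vectors of length at most $1$. By (G1) and (G2), the number of $r\in\mathcal B_i$ that solve \eqref{obs} is $\ll1/\det\mathcal N'$. The lattice $\mathcal N'$ is primitive in $\mathcal D$, and its annihilator contains $g_1$ and $g_2$. So (G4) gives $\det\mathcal N'\geq\det\mathcal D\cdot\det\Gamma(y)$. Dividing by $\#\mathcal B_i$ and using \eqref{detD}, we see that $r_i$ solves \eqref{obs} with probability $\ll R/\det\Gamma(y)$. The first assertion follows from the independence of the rows.

For the second, put $T_1=\max(T,\|g_1\|_*,\|g_2\|_*)$. Intersect $\Gamma(y)$ with the span of its vectors of length at most $T_1$. The resulting lattice contains $g_1$ and $g_2$. If its rank were smaller than that of $\Gamma(y)$, its determinant would be $\ll\det\Gamma(y)/T$ by (G1). This contradicts minimality.
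\end{proof}

The projection of $\Gamma(y)$ to $\Z^3$ contains $P_1$ and $P_2$, so it has rank $2$ or $3$. We call $y$ \emph{ordinary} in the first case and \emph{exceptional} in the second. For a sublattice $\Gamma\subset\mathcal D^*$, write $\Gamma_0=\Gamma\cap(\Lambda^*\oplus0)$.

\subsection{The ordinary matrices $y$}

\begin{lem}\label{ordinary}
We have
\[
\sum_{y\text{ ordinary}}\big(R/\det\Gamma(y)\big)^l\ll D_0^{3-l}.
\]
\end{lem}

\begin{proof}
Let $\Gamma=\Gamma(y)$. As $\mu$ is primitive, the projection of $\Gamma$ to $\Z^3$ equals $\Z P_1+\Z P_2$. Since $\|p\|_*\gg|p|$, this projection has determinant $\gg|\mu|\gg T^2$. Nonzero vectors of $\Gamma_0$ have length at least $Y\tau\gg1$, so $\det\Gamma_0\gg1$. The determinant of $\Gamma$ is at least the product of these two determinants. Hence $\det\Gamma\gg T^2$.

By Proposition~\ref{lattice}(iii), $\#\mathcal Y\ll(Q^2(RQ)^{l+1})^2$. Since $T=DR^2Q$, the sum is
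\[
\ll Q^4(RQ)^{2l+2}(R/T^2)^l=D^{-2l}Q^6R^{2-l}\ll D^{3-l}R^{8+6\eta-l}.
\]
The lemma follows from $8+6\eta<19$ and the identity
\begin{equation}\label{Ddef}
D^{3-l}R^{\max(0,19-l)}=D_0^{3-l}.\qedhere
\end{equation}
\end{proof}

\subsection{The exceptional matrices $y$}
We count the lattices $\Gamma(y)$ through their reduced bases. By Lemma~\ref{single}, there is a constant $C_2$ such that every vector in such a basis has length at most $C_2T$. Define
\[
\Sigma_0=\sum_{0\neq p\in\Z^3}\Big(\frac{R^{1/3}}{\|p\|_*}\Big)^l,\qquad
\Sigma_1=\sum_{\substack{\gamma=(x,p)\in\mathcal D^*\\x\neq0,\ \|\gamma\|_*\leq C_2T}}\Big(\frac{R^{1/3}}{\|\gamma\|_*}\Big)^l,
\]
and put
\[
f_1=12+6\eta-\frac{2l}3,\qquad f_2=\frac{16}3+2\eta-\frac l3,\qquad f_j^+=\max(f_j,0).
\]

\begin{lem}\label{sums}
We have $\Sigma_0\ll1$ and $R^{f_2^+}\Sigma_1\ll D_0^{3-l}$.
\end{lem}

\begin{proof}
By Proposition~\ref{lattice}(i), the number of $p\in\Z^3$ with $\|p\|_*\leq t$ is $\ll1+t^3/R$. The same proposition bounds the nonzero $p$ below, and so $\Sigma_0\ll1$.

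Every vector in $\Sigma_1$ has length at least $Y\tau\asymp DR^{1/3}$. For $t\geq Y\tau$, Proposition~\ref{lattice}(iii) shows that the number of these vectors of length at most $t$ is
\[
\ll\frac{t^3}{R}\Big(\Big(\frac t{Y\tau}\Big)^4+Q^2\Big(\frac tY\Big)^{l+1}\Big).
\]
Multiply by $(R^{1/3}/t)^l$ and sum over dyadic $t$ with $Y\tau\leq t\ll T$. Since $l>7$, the first term is dominated by the smallest $t$. The second is dominated by the largest. Using $T=RYQ$ and $Y=DR$, we obtain
\[
\Sigma_1\ll D^{3-l}+R^{(l-3)/3}Q^2T^4Y^{-l-1}\ll D^{3-l}\big(1+R^{f_1}\big).
\]

In view of \eqref{Ddef}, it remains to check that $f_1^++f_2^+\leq\max(0,19-l)$. If $l\geq19$, then $\eta\leq4/51$, and $f_1$ and $f_2$ are both negative. Suppose that $9\leq l\leq18$. Then
\[
f_1+l=12+\frac l3+\frac8{l-2}\leq\frac{37}2,\qquad
f_2+l\leq\frac{52}3+2\eta,\qquad
f_1+f_2+l=\frac{52}3+8\eta.
\]
All three are less than $19$, because $\eta\leq4/21$.
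\end{proof}

\begin{lem}\label{exceptional}
We have
\[
\sum_{y\text{ exceptional}}\big(R/\det\Gamma(y)\big)^l\ll D_0^{3-l}.
\]
\end{lem}

\begin{proof}
Let $\Gamma$ be a lattice of rank $d$ that equals $\Gamma(y)$ for some exceptional $y$. Then $\Gamma_0$ has rank $d-3$. If $\Gamma(y')=\Gamma$ as well, then $(y_j-y_j',0)\in\Gamma_0$ for $j=1,2$. So each row of $y'$ lies in a fixed translate of a lattice of rank $d-3$, whose points are $\tau$-separated in the norm $|\cdot|$. That row has norm $O(RQ)$. The number of possible $y'$ is therefore $\ll(RQ/\tau)^{2(d-3)}$.

Let $\gamma_1,\dots,\gamma_d$ be a reduced basis of $\Gamma$. By (G1),
\[
\Big(\frac R{\det\Gamma}\Big)^l\ll R^{-l(d-3)/3}\prod_{i=1}^d\Big(\frac{R^{1/3}}{\|\gamma_i\|_*}\Big)^l.
\]
Since $(RQ/\tau)^2R^{-l/3}\asymp R^{f_2}$, the total contribution of $\Gamma$ is
\[
\ll R^{f_2(d-3)}\prod_{i=1}^d\Big(\frac{R^{1/3}}{\|\gamma_i\|_*}\Big)^l.
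\]

Let $k$ be the number of $\gamma_i$ outside $0\oplus\Z^3$. We have $k\geq1$ because $y\neq0$, and $k\geq d-3$ because the $\gamma_i$ are independent. A basis determines its lattice, so the sum in the lemma is
\[
\ll\sum_{d=3}^{l+4}\ \sum_{k=\max(1,d-3)}^{d}R^{f_2(d-3)}\,\Sigma_1^k\,\Sigma_0^{d-k}
\ll\sum_{k=1}^{l+4}\big(R^{f_2^+}\Sigma_1\big)^k.
\]
By Lemma~\ref{sums}, this is $O(D_0^{3-l})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prob}]
Sum the bound of Lemma~\ref{single} over $y\in\mathcal Y$, and apply Lemmas~\ref{ordinary} and~\ref{exceptional}.
\end{proof}

\section{Proof of the main theorem}\label{sfinal}

It remains to arrange the primitivity conditions in \eqref{condP} and \eqref{condM}. The next lemma is known for centered cubes \cite{MRW}. We need it for shifted boxes with unequal sides, and we prove it by the method of Ekedahl \cite{Eke}.

\begin{lem}\label{coprime}
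Fix $s\geq1$ and $b\geq1$. Consider a random $s\times(s+1)$ matrix with independent entries, each uniform on a set of at least $H$ consecutive integers in $[-H^b,H^b]$. If $H$ is large in terms of $s$ and $b$, then the $s\times s$ minors are coprime with probability at least $1/3$.
\end{lem}

\begin{proof}
We must show that the matrix has rank $s$ modulo every prime. Fix a large number $w$. As $H\to\infty$, the probability that this holds for all $p\leq w$ tends to
\[
\prod_{p\leq w}\prod_{j=2}^{s+1}(1-p^{-j})\geq\prod_{j\geq2}\zeta(j)^{-1}>0.4.
\]

Now condition on the first $i-1$ rows, where $1\leq i\leq s$. We bound the probability that, for some $p>w$ modulo which these rows are independent, the $i$-th row lies in their span modulo $p$. We may assume that these rows have a nonzero minor $\Delta$ of order $i-1$, with $\Delta=1$ if $i=1$.

The span has codimension at least $2$, so a single prime contributes at most $(1/p+1/H)^2$. The primes $w<p\leq H$ thus contribute $O(1/w)$. A nonzero minor has $O_{s,b}(1)$ prime factors greater than $H$. So the primes $p>H$ dividing $\Delta$ contribute $O_{s,b}(H^{-2})$.

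For the remaining primes, border $\Delta$ by the $i$-th row and by each of two unused columns. This gives minors
\[
\Delta_1=\pm\Delta x_1+e_1,\qquad \Delta_2=\pm\Delta x_2+e_2,
\]
where $x_1,x_2$ are distinct entries of the $i$-th row and $e_1,e_2$ depend on neither. The prime $p$ must divide both minors. The probability that $\Delta_1=0$ is at most $1/H$. Otherwise $\Delta_1$ has $O_{s,b}(1)$ prime factors $p>H$. Each of them that does not divide $\Delta$ divides $\Delta_2$ with conditional probability at most $2/H$.

Summing over $i$, the primes $p>w$ cause a loss of $O_{s,b}(1/w+1/H)$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{strong} and~\ref{main}]
Choose $a$ as in Proposition~\ref{lattice}. Apply Lemma~\ref{coprime}, with $s=2$, to the integral matrices whose entries are within $T/R$ of those of $TF^T$. The transpose of one of them is a matrix $P$ satisfying \eqref{condP}.

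Next choose $M$ at random from the boxes \eqref{box}. Write its rows in the basis $w_0,\dots,w_l$. The coordinates are independent, and each is uniform on an interval of length $\gg R^{1/3}$. For large $m$ they are bounded by a power of $R$ that depends only on $n$. By Lemma~\ref{coprime}, with $s=l$, the rows are part of a basis of $\Lambda$ with probability at least $1/3$.

Now fix $D_0$, in terms of $n$ and $\Omega$, so large that the probability in Proposition~\ref{prob} is less than $1/4$. For large $m$, some $M$ then satisfies \eqref{condM} and has no obstruction. Proposition~\ref{criterion} gives an integral matrix $B$ of determinant $m$, with $\Z^n/\Z^nB$ cyclic, such that
\[
|m^{-1/n}B-A|\ll Y/X=1/R\ll m^{-\frac1{(2+\delta)n}}=m^{-\frac1{\kappa_nn}}.
\]
For the finitely many remaining $m$, take $B=\operatorname{diag}(1,\dots,1,m)$ and enlarge the constant. This proves Theorem~\ref{strong}. Theorem~\ref{main} is its case $n\geq22$.
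\end{proof}

\begin{proof}[Proof of Corollary~\ref{hecke}]
Write $x=\Z^ng$ and $y=\Z^nh$, with $g$ and $h$ in a fixed compact subset of $SL_n(\R)$. Apply Theorem~\ref{strong} to $A=hg^{-1}$. The lattice $m^{-1/n}\Z^nBg$ belongs to $\mathcal H_m(x)$ and is within $O(m^{-1/(2n)})$ of $y$.

Conversely, suppose that $y$ is within a small distance $r$ of $\mathcal H_m(x)$. Then $|m^{-1/n}B-hg^{-1}|\ll r$ for some integral $B$ of determinant $m$. Let $h$ range over a closed ball whose image lies in $\mathcal C$. The matrices $hg^{-1}$ fill a compact set with nonempty interior, and Theorem~\ref{repthm} gives the lower bound.
\end{proof}

\begin{thebibliography}{MRW11}

\bibitem[Cas57]{CasDA}
J.~W.~S. Cassels.
\newblock {\em An introduction to Diophantine approximation}.
\newblock Cambridge University Press, 1957.

\bibitem[Cas59]{CasGN}
J.~W.~S. Cassels.
\newblock {\em An introduction to the geometry of numbers}.
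\newblock Springer, 1959.

\bibitem[Chi95]{Chiu}
P.~Chiu.
\newblock Covering with Hecke points.
\newblock {\em J. Number Theory}, 53(1):25--44, 1995.

\bibitem[COU01]{COU}
L.~Clozel, H.~Oh, and E.~Ullmo.
\newblock Hecke operators and equidistribution of Hecke points.
\newblock {\em Invent. Math.}, 144(2):327--351, 2001.

\bibitem[Eke91]{Eke}
T.~Ekedahl.
\newblock An infinite version of the Chinese remainder theorem.
\newblock {\em Comment. Math. Univ. St. Paul.}, 40(1):53--59, 1991.

\bibitem[Gao26]{Gao}
S.~Gao.
\newblock Arithmetic matrix approximation and rank-constrained lifts.
\newblock arXiv:2612.36054, 2026.

\bibitem[Har90]{Har}
G.~Harman.
\newblock Approximation of real matrices by integral matrices.
\newblock {\em J. Number Theory}, 34(1):63--81, 1990.

\bibitem[JK24]{JK}
S.~Jana and A.~Kamber.
\newblock Optimal Diophantine exponents for $\mathrm{SL}(n)$.
\newblock {\em Adv. Math.}, 443:109613, 2024.

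\bibitem[KV23]{KV}
A.~Kamber and P.~P. Varj\'u.
\newblock Lifting all elements in $\mathrm{SL}_n(\mathbb Z/q\mathbb Z)$.
\newblock arXiv:2310.10269, 2023.

\bibitem[MRW11]{MRW}
G.~Maze, J.~Rosenthal, and U.~Wagner.
\newblock Natural density of rectangular unimodular integer matrices.
\newblock {\em Linear Algebra Appl.}, 434(5):1319--1324, 2011.

\bibitem[Sar19]{Sar}
N.~T. Sardari.
\newblock Optimal strong approximation for quadratic forms.
\newblock {\em Duke Math. J.}, 168(10):1887--1927, 2019.

\bibitem[Sch68]{Sch}
W.~M. Schmidt.
\newblock Asymptotic formulae for point lattices of bounded determinant and subspaces of bounded height.
\newblock {\em Duke Math. J.}, 35:327--339, 1968.

\bibitem[Tij86]{Tij}
R.~Tijdeman.
\newblock Approximation of real matrices by integral matrices.
\newblock {\em J. Number Theory}, 24(1):65--69, 1986.

\bibitem[TV09]{TV}
T.~Tao and V.~Vu.
\newblock Inverse Littlewood--Offord theorems and the condition number of random discrete matrices.
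\newblock {\em Ann. of Math. (2)}, 169(2):595--632, 2009.

\end{thebibliography}

\end{document}
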